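\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cA}{{\mathcal A}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\wet}{wet}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[The no-horizon condition in Bartnik's mass]{The no-horizon condition in Bartnik's quasi-local mass: lower bounds, strict positivity, and a conjecture of Huisken and Ilmanen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To make the Bartnik mass a function of boundary data, one commonly minimizes the ADM mass over extensions that contain no closed minimal surface, or none surrounding the boundary. The known lower bounds do not apply to these definitions, because a very small horizon might hide almost all of the boundary while cutting through it. We prove that nonnegative scalar curvature rules this out. In the absence of a surrounding horizon, every surface enclosing the boundary $\Sigma$ has area at least $|\Sigma|(1+C\max H)^{-2}$, where $C$ depends only on the intrinsic metric of $\Sigma$. The proof uses minimal capillary surfaces with varying contact angle. We deduce Bartnik's strict positivity conjecture for these definitions, and a lower bound in terms of the Hawking mass that is asymptotically sharp both near horizons and on large spheres. We also prove the conjecture of Huisken and Ilmanen that their version of the mass equals Bartnik's. Finally, we show that Bartnik's version, the boundary versions, and Bray's outward-minimizing version differ from one another, and that the boundary versions are not monotone.
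\end{abstract}

\maketitle

\section{Introduction}

This paper studies how much control the various ``no horizon'' conditions give over Bartnik's quasi-local mass \cite{Ba}. That mass is the infimum of the ADM mass over asymptotically flat (AF) manifolds of nonnegative scalar curvature extending a given region. We work in the time-symmetric setting, assume all 3-manifolds to be orientable, and use the terminology of J. Jauregui \cite{J}.

\begin{definition}
A compact, connected Riemannian 3-manifold $(\Omega,g_-)$ is an \emph{allowable region} if its scalar curvature satisfies $R\geq 0$ and its boundary $\Sigma$ is nonempty and connected, with outward mean curvature $H_->0$. Its \emph{Bartnik data} are $H_-$ and the induced metric $\gamma$ on $\Sigma$. It is \emph{extendable} if it lies in the interior of a larger manifold with $R\geq0$.
\end{definition}

\begin{definition}
An \emph{admissible extension} of $\Omega$ is an AF manifold $(M,g_+)$ with $R\geq 0$ and boundary $(\Sigma,\gamma)$, whose mean curvature toward infinity satisfies $H_+\leq H_-$. All of these are said to be of \emph{Type 3}. The extension is of \emph{Type 2} if $H_+=H_-$, and of \emph{Type 1} if the glued metric on $M\cup\Omega$ is smooth.
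\end{definition}

\paragraph{\emph{Condition $\cN$:}}
If $\Omega$ may be hidden behind a small neck, the infimum of the mass is zero. A non-degeneracy condition $\cN$ is therefore imposed on the extensions. By a \emph{horizon} we mean a closed, possibly immersed, minimal surface. The five choices of $\cN$ collected in \cite[Section 5]{J} give the following masses.
\begin{enumerate}
\item[(i)] $m_B$ (Bartnik \cite{Ba}): $M\cup\Omega$ contains no horizon.
\item[(ii)] $m_{HI}$ (Huisken--Ilmanen \cite{HI}): $M$ may have additional minimal boundary components, and $M\cup\Omega$ contains no other horizon.
\item[(iii)] $m_h$: $M$ contains no horizon.
\item[(iv)] $m_s$: no horizon in the interior of $M$ \emph{surrounds} $\Sigma$, that is, separates it from infinity.
\item[(v)] $m_o$ (Bray \cite{Br}): $\Sigma$ is outward-minimizing in $M$.
\end{enumerate}
In (i) and (ii) the extensions are of Type 1. In (iii)--(v), unless we say otherwise, any one type may be used: our lower bounds are proved for Type 3, and our examples are of Type 1. Evidently $m_s\leq m_h\leq m_B$.

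The masses $m_h$ and $m_s$ are widely used (see \cite{AJ,CCMM,Mc2}), since for Types 2 and 3 they depend only on the Bartnik data. Nevertheless, to our knowledge, their strict positivity has remained open, even for a round ball in $S^3$. The difficulty is the following scenario. Hide $\Omega$ behind a tiny horizon, but let a still tinier cap of $\Sigma$ stick out through it. The horizon is then not a closed surface in $M$, so it is not forbidden by (iii) or (iv). The usual maximum principle does not exclude this, since there is no bound on the curvature of $M$ or on the second fundamental form of $\Sigma$.

Our main result is that $R\geq 0$ does exclude it. Let $\cA(M)$ be the least area of a surface enclosing $\Sigma$ in $M$. We use two scale-invariant numbers. The first is
$$h=|\Sigma|^{1/2}\max_\Sigma H_-.$$
The second is any $\ell\in(0,1]$ such that every simple closed curve in $(\Sigma,\gamma)$ of length $L\leq \ell|\Sigma|^{1/2}$ bounds a disk of area at most $L^2/3\pi$. Such an $\ell$ exists for every $\gamma$, because $3\pi<4\pi$.

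\begin{thm}\label{thm_main}
There is a constant $C$, depending only on $\ell$, such that every admissible extension $M$ of an allowable region with no surrounding horizon satisfies
$$\cA(M)\geq \frac{|\Sigma|}{(1+Ch)^2}.$$
\end{thm}

There is no restriction on the genus of $\Sigma$ or the topology of $M$. Condition (v) says that $\cA(M)=|\Sigma|$, so the weakest no-horizon condition implies a quantitative form of Bray's condition. This yields a lower bound in terms of the Hawking mass
$$m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\left(1-\frac1{16\pi}\int_\Sigma H_-^2\right).$$

\begin{thm}\label{thm_hawking}
Let $\Omega$ be an extendable allowable region with $m_H(\Sigma)\geq0$, and let $m$ be any of the five masses. With $C$ as above,
$$m(\Omega)\geq \frac{m_H(\Sigma)}{1+Ch}.$$
If moreover $16\pi-\int_\Sigma H_-^2\leq (1+Ch)^{-2}|\Sigma|\min_\Sigma H_-^2$, then $m(\Omega)\geq m_H(\Sigma)$.
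\end{thm}

\begin{cor}\label{cor_limits}
\begin{enumerate}
\item[(a)] Fix a metric $\gamma$ on $S^2$ with $\lambda_1(-\Delta+K)>0$, where $K$ is the Gauss curvature. For extendable allowable regions with boundary metric $\gamma$, the Type 3 masses $m_s$, $m_h$, $m_o$ all equal $\sqrt{|\Sigma|/16\pi}+O(h)$ as $h\to0$.
\item[(b)] For the ball of radius $r$ in the unit sphere $S^3$, all five masses tend to $\frac12$ as $r\nearrow\frac\pi2$.
\item[(c)] In an AF manifold without boundary and with $R\geq0$, the masses $m_s$ and $m_h$ of the regions inside large coordinate spheres tend to the ADM mass.
\end{enumerate}
\end{cor}

Theorem \ref{thm_main} also gives Bartnik's strict positivity conjecture for the definitions (iii) and (iv), whatever the sign of the Hawking mass.

\begin{thm}\label{thm_pos}
For an allowable region $\Omega$, we have $m_h(\Omega)\geq m_s(\Omega)>0$ unless the interior of $\Omega$ embeds isometrically in $\R^3$.
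\end{thm}

\begin{remark}
The embedding need not be injective on $\Sigma$, by examples of M. Anderson and Jauregui \cite{AJ}.
\end{remark}

Jauregui \cite{J} points out that it is unknown whether any two of the five masses agree, and records the conjecture of G. Huisken and T. Ilmanen that the first two do. We decide every pair except $m_h$ and $m_s$, whose equality we leave open.

\begin{thm}\label{thm_HI}
For every allowable region, $m_B(\Omega)=m_{HI}(\Omega)$.
\end{thm}

\begin{thm}\label{thm_differ}
\begin{enumerate}
\item[(a)] If an allowable region $\Omega\subset\R^3$ is not outward-minimizing, then $m_o(\Omega)>0$, while the other four masses vanish.
\item[(b)] For every $\epsilon>0$ there are extendable allowable regions $\Omega'\subset\Omega$, both diffeomorphic to a ball and free of horizons, such that
$$m_s(\Omega)\leq m_h(\Omega)<\epsilon\qquad\text{and}\qquad m_B(\Omega)\geq m_h(\Omega')\geq m_s(\Omega')>\tfrac12-\epsilon.$$
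In particular, $m_h$ and $m_s$ are not monotone under inclusion.
\end{enumerate}
\end{thm}

\paragraph{\emph{Prior results:}}
Huisken and Ilmanen \cite{HI} proved that $m_{HI}$ vanishes only on flat regions. C. Dong and A. Song \cite{DS} improved flatness to embeddability in $\R^3$. Both results rely on the exclusion of horizons that cross $\Sigma$. The Hawking mass bound of \cite{HI} requires an outward-minimizing surface. In the spacetime setting, see \cite{AKMS} for positivity in the presence of black holes.

For minimal boundaries with $\lambda_1(-\Delta+K)>0$, C. Mantoulidis and R. Schoen \cite{MS} computed the mass. There the scenario above cannot occur, because the boundary is a barrier. Upper bounds for $H_->0$ were obtained in \cite{CCMM,J,CH}, among other works, and Corollary \ref{cor_limits}(a) supplies the matching lower bound. Local minimality of static extensions is proved in \cite{AH}.

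The three boundary conditions are compared in \cite{J} and by S. McCormick in \cite{Mc1}. Jauregui also proved $m_s\leq m_o$ for Type 3, when $\Sigma$ is a sphere with $\lambda_1(-\Delta+K)>0$. The possible failure of monotonicity is raised in \cite[Section 5]{J}.

Our proof of Theorem \ref{thm_main} draws on three earlier ideas. Capillary surfaces were used in scalar curvature comparison by M. Gromov and by C. Li \cite{Li}. M. Eichmair and T. Koerber \cite{EK} varied the contact angle of minimal capillary surfaces in $\R^3$ to prove an extrinsic Penrose inequality. Obtaining a differential inequality for a minimum value from the second variation goes back to C. Bavard and P. Pansu \cite{BP}.

\section{Preliminaries}

AF manifolds are connected and complete, and have one end. The metric decays with two derivatives at a rate greater than $\frac12$, and the scalar curvature is integrable. We write $\Per(U;O)$ for the perimeter of $U$ in an open set $O$. We will use the following known results.

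\smallskip
\paragraph{\emph{Hulls}} (see \cite[Section 1]{HI}). Let $D$ be a compact set in an AF manifold that is locally a finite union of smooth domains. Among the bounded sets containing $D$ there is a largest one of least perimeter, the \emph{hull} $E$. It is outward-minimizing. Since $D$ satisfies an interior ball condition, $\partial E$ is $C^{1,1}$. It is a smooth minimal surface away from $\partial D$. Almost everywhere on $\partial E\cap\partial D$, its mean curvature is nonnegative and equals that of $\partial D$.

\smallskip
\paragraph{\emph{Exterior regions.}} Let $X$ be AF, without boundary, with $R\geq0$ and mass $m$. By \cite[Lemma 4.1]{HI}, the metric completion $X_{\rm ext}$ of the region outside all horizons is diffeomorphic to $\R^3$ minus finitely many balls. Its boundary is area-minimizing and consists of minimal spheres, and it contains no other horizon. Then
\begin{equation}\label{eqn_penrose}
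m\geq\sqrt{|\partial X_{\rm ext}|/16\pi}\qquad\text{and}\qquad m\geq m_H(S).
\end{equation}
The first inequality is from \cite{Br}. The second is from \cite[Sections 5--8]{HI}. It holds for any closed, connected $C^{1,1}$ surface $S\subset \interior X_{\rm ext}$ which, together with the boundary spheres outside it, is outward-minimizing.

\smallskip
\paragraph{\emph{Smoothing.}} Let $M$ be an admissible extension of $\Omega$.
\begin{enumerate}
\item[(S1)] The metric on $M\cup\Omega$ is a uniform limit of smooth AF metrics with $R\geq0$, with convergence of the masses. The convergence is locally smooth away from $\Sigma$ \cite{Mi}.
\item[(S2)] If $\Omega$ is extendable, then $g_+$ is a uniform limit of Type 1 admissible extensions, with convergence of the masses \cite{J}.
\item[(S3)] For any $\epsilon>0$, one can change the metric on $\Omega$ alone so that $M\cup\Omega$ is smooth and has $R\geq-\epsilon$.
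\end{enumerate}
For (S3), first make $H_->H_+$ by a $C^2$-small conformal factor equal to $1$ on $\Sigma$. Then continue $g_+$ smoothly into $\Omega$ and apply \cite[Theorem 5]{BMN}. That theorem interpolates between the two metrics in an arbitrarily thin collar, with scalar curvature at least the smaller of the two, up to an arbitrarily small error.

\section{Minimal capillary surfaces}

Let $Y$ be a Riemannian 3-manifold with compact boundary $\Sigma$, and let $H$ be the mean curvature of $\Sigma$ in the direction pointing into $Y$. For $U\subset Y$ of finite perimeter, let $\wet(U)$ be the area of its trace on $\Sigma$. Define
$$F_\lambda(U)=\Per(U;\interior Y)-\lambda\wet(U),\qquad \lambda=\cos\theta.$$

Suppose $0<\theta<\frac\pi2$ and $U$ minimizes $F_\lambda$ under compactly supported changes. By \cite{Ta,DM} and Schauder theory, the closure $P$ of $\partial U\cap\interior Y$ is a smooth embedded minimal surface. It meets $\Sigma$ exactly along $\partial P$, at the angle $\theta$, and $\partial P$ is the boundary of the wet part of $\Sigma$.

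Deform $U$ by a flow tangent to $\Sigma$, with outward normal speed $\varphi$ on $P$. Then
\begin{align}
\delta \wet&=\frac1{\sin\theta}\int_{\partial P}\varphi,\qquad\qquad \delta F_\lambda=0,\label{eqn_first}\\
\delta^2F_\lambda&=\int_P|\nabla\varphi|^2+\Big(K-\tfrac12R-\tfrac12|\mathrm{II}|^2\Big)\varphi^2+\int_{\partial P}\Big(\kappa+\frac H{\sin\theta}\Big)\varphi^2.\label{eqn_second}
\end{align}
Here $K$ and $\mathrm{II}$ are the Gauss curvature and second fundamental form of $P$, and $\kappa$ is the geodesic curvature of $\partial P$ in $P$. Formula \eqref{eqn_second} is the second variation of \cite{RS}, rearranged with the Gauss equation as in \cite{Li}. The only curvature of $\Sigma$ that appears is $H$.

The test function $\varphi=1$ will not suffice when $\partial P$ is very short. For that case we adapt the test functions of Pogorelov and of Colding--Minicozzi \cite{CM}.

\begin{lemma}\label{lemma_test}
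Let $P$ be a compact, connected surface with area $p\leq1$ and boundary length $L>0$. There is a smooth function $\varphi$, equal to $1$ on $\partial P$, such that
$$J(\varphi):=\int_P|\nabla\varphi|^2+\big(K+\tfrac12\big)\varphi^2+\int_{\partial P}\kappa\ \leq\ \min\Big\{7,\ \frac{6L}{\sqrt p}\Big\}.$$
\end{lemma}

\begin{proof}
By Gauss--Bonnet, $J(1)\leq2\pi+\frac12<7$. For the other bound, let $s$ be the distance to $\partial P$, let $\rho=\max s$, and let $l(t)$ be the length of $\{s=t\}$. Put
$$G(t)=\int_{\{s\leq t\}}K+\int_{\partial P}\kappa.$$
The Fiala--Hartman inequality \cite[Chapter 4]{SST} states that $l'\leq 2\pi\chi(\{s\leq t\})-G$ in the sense of distributions, with $l(0^+)=L$.

For almost every $t<\rho$, each component of $\{s\leq t\}$ has at least two boundary curves, because $P$ is connected. Its Euler characteristic is therefore nonpositive. For $t>\rho$ we have $l=0$ and $G\leq2\pi$. Hence
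$$G\leq -l'+2\pi\mathbf 1_{\{t>\rho\}}\quad\text{on }(0,\infty).$$

Take $\varphi=(1-s/r)_+$ with $r=\sqrt{p/7}$, and let $p_r$ be the area of $\{s<r\}$. Integration by parts gives
$$\int_PK\varphi^2+\int_{\partial P}\kappa=\int_0^r\frac2r\Big(1-\frac tr\Big)G(t)\,dt\leq\frac{2L}r-\frac{2p_r}{r^2}+2\pi\mathbf 1_{\{r>\rho\}}.$$
Since $\int|\nabla\varphi|^2=p_r/r^2$, we obtain
$$J(\varphi)\leq\frac{2L}r-\Big(\frac7p-\frac12\Big)p_r+2\pi\mathbf 1_{\{r>\rho\}}\leq\frac{2L}{r}.$$
The last step uses that $p_r=p$ when $r>\rho$. As $2\sqrt7<6$, a smooth approximation of $\varphi$ has the required property.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}

If there is no surrounding horizon, the boundary of the hull of $\Omega$ touches $\Sigma$. So it suffices to prove the following quantitative form of the strong maximum principle.

\begin{prop}\label{prop_touch}
Let $X$ be a smooth AF manifold without boundary and with $R\geq-1$. Let $\Omega\subset X$ be a compact domain whose boundary $\Sigma$ is smooth and connected, has area $1$, and has mean curvature $H\leq h$ for some $h>0$.

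Let $S$ be a closed, connected, embedded, two-sided $C^1$ surface that meets $\Sigma$ but not $\interior\Omega$. Suppose that $S$ has an open one-sided collar $N$, disjoint from $\Omega$, in which it minimizes area. That is,
\begin{equation}\label{eqn_one_sided}
\Per(W;N)\geq|\text{trace of $W$ on $S$}|
\end{equation}
for all $W\subset N$ with compact closure in $N\cup S$. Then $|S|\geq(1+Ch)^{-2}$, where $C$ depends only on the constant $\ell$ of $\Sigma$.
\end{prop}

The plan is to minimize $F_{\cos\theta}$ between $\Sigma$ and $S$, and to follow the area $a(\theta)$ of the dry part of $\Sigma$. Because $S$ touches $\Sigma$, this area is positive for every $\theta>0$. The second variation and the isoperimetric inequality on $\Sigma$ then force it to grow rapidly with $\theta$. On the other hand, $a(\theta)\cos\theta$ never exceeds $|S|$.

\subsection{A topological reduction}
Fix $x\in S\cap\Sigma$. Pass to the covering of $X$ associated with the subgroup of $\pi_1(X,x)$ generated by the images of $\pi_1(\Omega,x)$ and $\pi_1(S,x)$. The inclusions of $\Omega$ and $S\cup N$ lift to embeddings through the base point. We keep the same names for these lifts, and disregard all other lifts. The cover is complete, has bounded geometry, and has $R\geq -1$.

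Every loop in the cover is homologous to a sum of loops in $\interior\Omega$ and in $N$. Therefore:
\begin{equation}\label{eqn_top}
\begin{gathered}
\text{a compact mod 2 cycle of dimension two that misses $\interior\Omega\cup N$}\\
\text{has even intersection number with every loop.}
\end{gathered}
\end{equation}
In particular, $S$ separates the cover. As $S$ and $\Sigma$ are tangent at $x$, the sets $\interior\Omega$ and $N$ lie on opposite sides of $S$.

Let $T$ be the closed side containing $\Omega$, with $\interior\Omega$ removed, and set $Y=T\cup N$. Then $Y$ is a smooth, connected, noncompact manifold with boundary $\Sigma$.

\subsection{The minimizers}
For $\lambda\in[0,1]$, let
$$e(\lambda)=\inf\{F_\lambda(U)\ :\ U\subset T\},$$
where $U$ need not be bounded. The infimum is attained, because
$$F_\lambda(U)+\lambda=(1-\lambda)\Per(U;\interior Y)+\lambda\Per(U\cup\Omega)$$
is lower semicontinuous under $L^1_{\rm loc}$ convergence. The function $e$ is concave and Lipschitz, and $e(0)=0$.

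Set $A=1+e(1)$. Testing with $U=\emptyset$ and $U=T$ gives
$$A\leq\min\{1,|S|\}.$$
We will bound $A$ from below.

The constraint $U\subset T$ is not active. Suppose $U'\subset Y$, and $W=U'\cap N$ has compact closure in $N\cup S$. Removing $W$ saves the area $\Per(W;N)$. The free boundary it creates and the wet area it loses add up to at most the area of the trace of $W$ on $S$. By \eqref{eqn_one_sided},
\begin{equation}\label{eqn_free}
F_\lambda(U')\geq F_\lambda(U'\cap T)\geq e(\lambda).
\end{equation}

Now let $0<\theta<\frac\pi2$, and let $U$ be a minimizer for $\lambda=\cos\theta$. By \eqref{eqn_free}, the previous section applies to its free boundary $P$. Write $b=\wet(U)$ and $a=1-b$. Since $F_\lambda+\lambda\leq F_1+1$,
\begin{equation}\label{eqn_upper}
|P|+a\cos\theta\leq A.
\end{equation}
In particular, $P$ is compact, by the monotonicity formula and bounded geometry. Let $P_i$ be its components and $L_i$ their boundary lengths, and put $\Lambda^2=\sum_iL_i^2$.

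\begin{lemma}\label{lemma_structure}
We have $a>0$, and at least one of the following holds:
\begin{enumerate}
\item[(I)] $\Lambda^2\geq\min\{\ell^2,3\pi b\}$;
\item[(II)] $b>\frac12$, and some component $P_0$ satisfies $L_0^2\geq a$ and $|P_0|+L_0^2\geq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a=0$, then $\partial P$ is empty and $U$ contains a neighborhood of $\Sigma$ in $Y$. This is impossible, since every neighborhood of $x$ meets $N$.

If some curve of $\partial P$ is longer than $\ell$, then (I) holds. Otherwise, each curve of $\partial P$ bounds a disk in $\Sigma$ as in the definition of $\ell$. Adding the corresponding disks to $P_i$ gives a mod 2 cycle, so $P_i$ separates $Y$ by \eqref{eqn_top}.

The set $Y\setminus\overline U$ is connected. Indeed, a component not containing $N$ could be added to $U$, which would lower $F_\lambda$. It follows that each component $U_i$ of $U$ has exactly one free boundary component $P_i$.

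Put $b_i=\wet(U_i)$. The mod 2 sum of the disks bounded by the curves of $\partial P_i$ is either the wet set of $U_i$ or its complement. Hence
$$L_i^2\geq3\pi\min\{b_i,1-b_i\}.$$
If all $b_i\leq\frac12$, summing gives (I). If $b_0>\frac12$, then $L_0^2\geq1-b_0\geq a$. Using $U_0$ as a competitor for $e(1)$ then gives $A\leq|P_0|+1-b_0\leq|P_0|+L_0^2$, which is (II).
\end{proof}

\subsection{A differential inequality}
Where $e$ is differentiable, every minimizer has $b=-e'(\lambda)$. We may therefore regard $a$ and $b$ as functions of $\theta$, with $a$ nondecreasing. Primes on $a$ and $b$ denote derivatives in $\theta$.

\begin{lemma}\label{lemma_ode}
For almost every $\theta\in(0,\frac\pi2)$,
\begin{align}
a'&\geq\frac{\ell^2}{10}\cdot\frac{\sqrt{a}}{\theta/\sqrt A+h}&&\text{if }a\leq\tfrac12,\label{eqn_ode1}\\
-b'&\geq\frac{\min\{\ell^2/8,\ b\}}{\theta}&&\text{if }b\leq\tfrac12\text{ and }\theta\geq h.\label{eqn_ode2}
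\end{align}
\end{lemma}

\begin{proof}
Note that $A>0$, by \eqref{eqn_upper} and Lemma \ref{lemma_structure}. Choose $\theta$ so that $e$ is twice differentiable at $\lambda=\cos\theta$. All sums below run over the components with $L_i>0$.

Let $\varphi_i$ be given by Lemma \ref{lemma_test} on $P_i$, and set
$$J_i=\min\Big\{7,\frac{6L_i}{\sqrt{|P_i|}}\Big\},\qquad Q_i=J_i+\frac{hL_i}{\sin\theta}.$$
By \eqref{eqn_second}, the second variation in the direction $\varphi_i$ is at most $Q_i$. Flow each $P_i$ with speed $\varphi_i$ for the time $t_i=\epsilon L_i/(Q_i\sin\theta)$. By \eqref{eqn_first} and \eqref{eqn_free},
\begin{align*}
e(\lambda+\epsilon)&\leq e(\lambda)+\frac12\sum_iQ_it_i^2-\epsilon\Big(b+\sum_i\frac{t_iL_i}{\sin\theta}\Big)+o(\epsilon^2)\\
&=e(\lambda)-\epsilon b-\frac{\epsilon^2}2\sum_i\frac{L_i^2}{Q_i\sin^2\theta}+o(\epsilon^2).
\end{align*}
Since $a'=-e''(\lambda)\sin\theta$ and $\sin\theta\leq\theta$, this gives
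\begin{equation}\label{eqn_master}
a'\geq\sum_i\frac{L_i^2}{J_i\theta+hL_i}\geq\frac{\Lambda^2}{7\theta+h\Lambda}.
\end{equation}
The last expression is increasing in $\Lambda$.

Suppose $a\leq\frac12$. In case (I) we have $\Lambda\geq\ell$, so $a'\geq\ell^2/(7\theta+h)$. This implies \eqref{eqn_ode1}, since $a,A\leq1$. In case (II), either $|P_0|\geq A/2$ or $L_0^2\geq A/2$. Either way $J_0\leq10L_0/\sqrt A$, and the term $i=0$ in \eqref{eqn_master} gives
$$a'\geq\frac{L_0}{10\theta/\sqrt A+h}.$$
As $L_0\geq\sqrt a$, this again implies \eqref{eqn_ode1}.

Suppose $b\leq\frac12$ and $\theta\geq h$. Then (I) holds, and \eqref{eqn_master} gives $-b'\geq\min\{\ell^2,3\pi b\}/(8\theta)$. This implies \eqref{eqn_ode2}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop_touch}]
Since $a$ is positive and nondecreasing, the inequalities of Lemma \ref{lemma_ode} may be integrated; jumps and singular parts have the favorable sign.

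Let $\theta_0=h\sqrt A$. For $\theta\geq\theta_0$, and as long as $a\leq\frac12$, inequality \eqref{eqn_ode1} gives
$$\sqrt{a(\theta)}\geq\frac{\ell^2}{40}\sqrt A\,\log\frac\theta{\theta_0}.$$
The right side equals $2\sqrt A$ at $\theta=k\theta_0$, where $k=\exp(80/\ell^2)$. But \eqref{eqn_upper} gives $a\leq2A$ for $\theta\leq\frac\pi3$. So if $k\theta_0\leq1$, then $a>\frac12$ for $\theta>k\theta_0$, and hence $A\geq\frac14$. If instead $k\theta_0>1$, then $A>(kh)^{-2}$. In either case,
\begin{equation}\label{eqn_large_h}
A\geq\min\big\{\tfrac14,(kh)^{-2}\big\}.
\end{equation}

Now suppose $kh\leq1$. Then $k\theta_0\leq kh\leq1$, so \eqref{eqn_ode2} applies for $\theta>kh$. It shows that $b\leq\ell^2/8$ for $\theta>k'h$, where $k'=k\exp(4/\ell^2)$, and that $\theta b(\theta)$ is nonincreasing from then on. As $b\leq1$, we conclude that $b(\theta)\leq k'h/\theta$ for all $\theta$. Therefore
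\begin{equation}\label{eqn_small_h}
1-A=e(0)-e(1)=\int_0^{\pi/2}b(\theta)\sin\theta\,d\theta\leq2k'h.
\end{equation}
Use \eqref{eqn_small_h} when $h\leq1/(4k')$ and \eqref{eqn_large_h} otherwise. This gives $|S|\geq A\geq(1+Ch)^{-2}$ with $C=4k'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Scale so that $|\Sigma|=1$. By (S3), we may regard $M$ as the exterior of $\Omega$ in a smooth manifold with $R\geq-1$. There, $\Sigma$ has mean curvature $H_+\leq h$.

Let $E$ be the hull of $\Omega$, so that $\cA(M)=|\partial E|$. If $\partial E$ were disjoint from $\Sigma$, it would be a surrounding horizon. So some component $S$ of $\partial E$ meets $\Sigma$. A thin collar of $S$ outside $E$ satisfies \eqref{eqn_one_sided}, because $E$ is outward-minimizing. Proposition \ref{prop_touch} now applies.
\end{proof}

\begin{remark}
If $M$ is diffeomorphic to $\R^3$ minus a ball, one can fill in the ball with any smooth metric. The covering is then trivial, and the curvature inside the ball is never used. For such $M$, Theorem \ref{thm_main} holds whether or not the Bartnik data bound an allowable region.
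\end{remark}

\section{Lower bounds and strict positivity}

\subsection{The Hawking mass}

\begin{proof}[Proof of Theorem \ref{thm_hawking}]
Scale so that $|\Sigma|=1$, and put
$$A_0=(1+Ch)^{-2},\qquad w=1-\frac1{16\pi}\int_\Sigma H_-^2,\qquad\eta=\frac{\min H_-^2}{16\pi}.$$
We bound the mass of any admissible extension with $\cA(M)\geq A_0$. By Theorem \ref{thm_main}, this covers (i), (iii), (iv) and (v). Case (ii) follows from Theorem \ref{thm_HI}, whose proof is independent of this section.

By (S2), there is a Type 1 extension with $\cA\geq A_0-\epsilon$ whose mass $m$ is within $\epsilon$ of that of $M$. Let $X$ be its union with $\Omega$. Fill the boundary spheres of $X_{\rm ext}$ with balls. Let $E$ be the hull of the union of these balls and the part of $\Omega$ lying in $X_{\rm ext}$.

If $\partial E$ is minimal, then it equals $\partial X_{\rm ext}$, which therefore encloses $\Omega$. In this case $\sqrt{16\pi}\,m\geq\sqrt{A_0-\epsilon}$, by \eqref{eqn_penrose}.

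Otherwise $\partial E$ has a non-minimal component $S$, which must meet $\Sigma$. Since its mean curvature is nonnegative, $S$ is disjoint from $\partial X_{\rm ext}$ by the strong maximum principle. So $S$ is embedded in $X$, and $|S|\geq A_0$ by Proposition \ref{prop_touch}. Together with the boundary spheres outside it, $S$ is outward-minimizing: intersect a competitor with $E$, and use the minimizing property of $\partial X_{\rm ext}$ in the other components of $E$. Thus $m\geq m_H(S)$. Moreover $|S|\geq|S\cap\Sigma|$ and $\int_SH^2=\int_{S\cap\Sigma}H_-^2$.

Let $d=1$ in the first case, and $d=|\Sigma\setminus S|$ in the second. In both cases,
$$\sqrt{16\pi}\,m\geq\sqrt{z-\epsilon}\,(w+\eta d),\qquad z=\max\{A_0,1-d\}.$$
We have $\sqrt z\,(w+\eta d)\geq\sqrt{A_0}\,w$, which gives the first assertion as $\epsilon\to0$. The additional hypothesis says that $w\leq A_0\eta$. In that case
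$$w+\eta d\geq w\Big(1+\frac d{A_0}\Big)\geq\frac wz\geq\frac w{\sqrt z},$$
which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_limits}]
In (a) and (b), $\ell$ is fixed and $\int H_-^2\leq h^2\to0$. So the lower bounds follow from the first part of Theorem \ref{thm_hawking}. The upper bound $\sqrt{|\Sigma|/16\pi}$ in (a) is proved in \cite[Section 7]{J}. In (b), there are rotationally symmetric Type 1 extensions, foliated by mean-convex spheres, with mass arbitrarily close to $\frac12\sin^3r$.

In (c), the manifold itself gives the upper bound, and we may assume that its mass is positive. After rescaling, the coordinate spheres become round. So $\ell$ can be fixed, $h$ is bounded, and both $\int H_-^2$ and $|\Sigma|\min H_-^2$ tend to $16\pi$. The second part of Theorem \ref{thm_hawking} applies, and the Hawking masses tend to the ADM mass \cite{FST}.
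\end{proof}

\subsection{Extensions of small mass}
The next lemma is proved by the method of Dong and Song \cite{DS}. We give the details because we also need its last assertion.

\begin{lemma}\label{lemma_zero}
Let $M_j$ be admissible extensions of an allowable region $\Omega$, with masses tending to zero and $\cA(M_j)\geq A>0$. Then there is an isometric embedding $y:\interior\Omega\to\R^3$. Moreover, $\int_{\R^3}|\nabla f|\geq A$ for every smooth, compactly supported $f:\R^3\to[0,1]$ that equals $1$ near the closure of the image of $y$.
\end{lemma}

\begin{proof}
By (S1), replace $M_j\cup\Omega$ by smooth manifolds $X_j$ with $R\geq0$ and masses less than $\epsilon_j\to0$. We can arrange that the metrics converge to $g_-$ uniformly on $\Omega$ and locally smoothly in its interior, and that surfaces enclosing $\Omega$ have area at least $A-o(1)$. In this proof $c$ denotes constants independent of $j$.

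\smallskip
\paragraph{Step 1: an area inequality.} Let $\phi_j:X_j\to[0,1]$ be compactly supported and Lipschitz, and suppose $\phi_j$ converges in $W^{1,1}(\Omega)$ to a constant $\tau$. Then
\begin{equation}\label{eqn_coarea}
\liminf_{j\to\infty}\int_{X_j}|\nabla\phi_j|\geq\tau A.
\end{equation}
Indeed, for $0<t<\tau$ the area of $\Sigma\cap\{\phi_j\leq t\}$ tends to zero, by the trace theorem. Now apply the area bound to $\Omega\cup\{\phi_j>t\}$, and use the coarea formula.

\smallskip
\paragraph{Step 2: harmonic coordinates.} By \cite{BKKS}, the exterior region of $X_j$ carries harmonic functions $y_j=(y_j^1,y_j^2,y_j^3)$ that are asymptotic to the coordinates at infinity, have Neumann boundary conditions, and satisfy
\begin{equation}\label{eqn_bkks}
\int\frac{|\nabla^2y_j^k|^2}{|\nabla y_j^k|}\leq16\pi\epsilon_j.
\end{equation}
Let $\sigma$ be the minimum of $\frac12$ and the norm of the matrix $\langle\nabla y_j^k,\nabla y_j^l\rangle-\delta^{kl}$. By the Neumann condition, $\sigma=\frac12$ near the boundary of the exterior region. Extend it by $\frac12$ to all of $X_j$. Then $\int|\nabla\sigma|^2\leq c\epsilon_j$.

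On $\{\sigma<\frac12\}$, the map $y_j$ is a local diffeomorphism of bounded distortion. For $\phi$ supported in this set, let $\phi_*(z)$ be the sum of $\phi$ over $y_j^{-1}(z)$. If $\phi$ has compact support, the Euclidean Sobolev inequality applied to $\sqrt{(\phi^2)_*}$ gives $\|\phi\|_{L^6}\leq c\|\nabla\phi\|_{L^2}$.

Put $s=\epsilon_j^{1/4}$. Taking for $\phi$ a cutoff function of $\sigma$ supported in $\{s/2\leq\sigma\leq 3s\}$, we find that $\{s\leq\sigma\leq2s\}$ has volume at most $c\epsilon_j^3s^{-6}$. Let $\chi_j$ equal $1$ where $\sigma\leq s$, equal $0$ where $\sigma\geq2s$, and be linear in $\sigma$ in between. By Cauchy--Schwarz,
$$\int|\nabla\chi_j|\leq c\epsilon_j^2s^{-4}\to0.$$
The function $n_j=(\chi_j)_*$ equals $1$ outside a compact set, and $\int|\nabla n_j|\to0$. Hence $n_j-1\to0$ in $L^{3/2}(\R^3)$.

\smallskip
\paragraph{Step 3: the embedding.} By the Poincar\'e inequality, a subsequence of $1-\chi_j$ converges in $W^{1,1}(\Omega)$ to a constant. By \eqref{eqn_coarea}, this constant is zero.

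The outermost horizons have areas tending to zero, by \eqref{eqn_penrose}. By the monotonicity formula, they eventually miss any given compact, connected domain in $\interior\Omega$. As $\chi_j\to1$ in measure, such a domain lies in the exterior region for large $j$. On it, $|\nabla y_j^k|^{1/2}\to1$ in $W^{1,2}$, by \eqref{eqn_bkks}.

By elliptic estimates, after translations and passing to a subsequence, $y_j$ converges locally smoothly to a local isometry $y:\interior\Omega\to\R^3$. If $y$ were not injective, the average of $n_j$ over some ball would be at least $2-o(1)$. So $y$ is an embedding.

\smallskip
\paragraph{Step 4: enclosing areas.} Given $f$, let $\phi_j=1-\chi_j(1-f\circ y_j)$. These functions have compact support and tend to $1$ in $W^{1,1}(\Omega)$. Also
$$\int|\nabla\phi_j|\leq\int|\nabla\chi_j|+(1+o(1))\int_{\R^3}n_j|\nabla f|\ \longrightarrow\ \int_{\R^3}|\nabla f|.$$
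The last assertion now follows from \eqref{eqn_coarea}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_pos}]
We have $m_s(\Omega)\geq0$, by (S1) and the positive mass theorem. If $m_s(\Omega)=0$, Theorem \ref{thm_main} shows that a minimizing sequence satisfies the hypotheses of Lemma \ref{lemma_zero}.
\end{proof}

\section{Equivalence of $m_B$ and $m_{HI}$}

We will replace each minimal boundary component of an extension by a ball of matter, without changing the mass and without creating a horizon.

Call a compact domain \emph{shrinkable} if it can be contracted to a point through a continuous family of smooth domains with strictly mean-convex boundaries. A shrinkable domain contains no horizon, by the comparison principle at a first point of contact. The following fill-in is based on the collars of \cite{MS}; compare \cite{MM}.

\begin{lemma}\label{lemma_fill}
Let $\gamma$ be a metric on $S^2$ with $\lambda_1=\lambda_1(-\Delta+K)>0$, and let $u>0$ be a first eigenfunction. Suppose a function $H>0$ satisfies
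\begin{equation}\label{eqn_fill}
\max(Hu)<2\sqrt{\lambda_1}\,\min u.
\end{equation}
Then there is a shrinkable ball with $R>0$, boundary metric $\gamma$, and boundary mean curvature greater than $H$.
\end{lemma}

\begin{proof}
Choose $\beta<\lambda_1\min u^2$ and $r_0\in(0,1)$ with $2\sqrt{\beta(1-r_0)}>\max(Hu)$. Let $r(t)$ increase from $r_0$ to $1$, with $(r')^2=\beta(1-r_0/r)$. Then $2rr''+(r')^2=\beta$, so the metric $u^2dt^2+r^2\gamma$ has scalar curvature
$$\frac2{r^2}\Big(\lambda_1-\frac\beta{u^2}\Big)>0.$$
Its slices have mean curvature $2r'/(ru)$. This exceeds $H$ at $r=1$, and tends to zero as $r\searrow r_0$.

By \cite[Section 1]{MS}, there is a metric $v^2dt^2+\gamma_t$ on $S^2\times[0,1]$ with $R>0$, where $\gamma_0$ is round, $\gamma_1=\gamma$, and the area form of $\gamma_t$ does not depend on $t$. Replace $\gamma_t$ by $e^{\epsilon(t-1)}\gamma_t$, with $\epsilon>0$ small. This keeps $R>0$ and makes all slices strictly mean-convex.

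Scale this second collar by $r_1^2$, and attach it to the part $r\geq r_1$ of the first. For $r_1$ close to $r_0$, the inner mean curvature at the junction exceeds the outer one. Close up the round end with a geodesic ball in a round 3-sphere whose boundary has larger mean curvature; this is possible for small $\epsilon$.

Smooth both junctions by Lemma \ref{lemma_glue} in the appendix. Near a junction, the given slices and the parallel surfaces used in that lemma are $C^2$-small graphs over it. They can therefore be joined through mean-convex surfaces outside the smoothing region. So the resulting ball is shrinkable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_HI}]
Clearly $m_{HI}\leq m_B$. Conversely, let $X=M\cup\Omega$ satisfy condition (ii). Its boundary consists of stable minimal spheres \cite[Lemma 4.1]{HI}. We construct a manifold satisfying (i) with the same mass. The construction is the same near each boundary sphere $S_0$.

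\smallskip
\paragraph{Step 1: good leaves.} By stability and the implicit function theorem, a collar of $S_0$ disjoint from $\Omega$ is foliated by spheres $S_t$, $0\leq t\leq t_0$, of constant mean curvature $H(t)$. (In the degenerate case, the kernel of the Jacobi operator is spanned by a positive function.) We have $H(t)>0$ for $t>0$, since otherwise minimizing area outside $S_t$ would produce another horizon.

Let $f>0$ be the lapse of this foliation. Then
$$H'=-\Delta f+\big(K-\tfrac12R-\tfrac12|\mathrm{II}|^2-\tfrac12H^2\big)f\leq-\Delta f+Kf.$$
So $\lambda_1(S_t)\geq H'(t)/\max f$ whenever $H'(t)>0$. Since $1/H\to\infty$ as $t\searrow0$, there is a sequence of times tending to zero along which $H'/H^2\to\infty$. The ratio $\max u/\min u$ for the first eigenfunctions stays bounded. Hence there are leaves arbitrarily close to $S_0$ that satisfy \eqref{eqn_fill}.

\smallskip
\paragraph{Step 2: a barrier.} Temporarily fill the boundary spheres with balls carrying any smooth metric. Let $D_0$ be the region inside a coordinate sphere so large that it, and all larger ones, are strictly mean-convex. Let $D_\tau$ be its level set flow by mean curvature.

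By the avoidance principle, $D_\tau$ contains the closed balls in its interior for every finite $\tau$. By \cite[Theorem 11.1]{Wh}, the sets $D_\tau$ decrease to a compact set bounded by closed minimal surfaces. Condition (ii) forces this set to be the union of the balls. So some $D_{\tau_0}$ lies inside the leaves $S_{t_0}$. There is then $t_1>0$ such that $\partial D_\tau$ stays outside the leaves $S_{t_1}$ for all $\tau\leq\tau_0$.

\smallskip
\paragraph{Step 3: the replacement.} Choose $t<t_1$ such that $S_t$ satisfies \eqref{eqn_fill}. On a thin layer just inside $S_t$, multiply the metric by $(1-e^{-1/d})^4$, where $d$ is the distance to $S_t$. The function $1-e^{-1/d}$ is strictly superharmonic for small $d$, so the new metric is smooth and has $R>0$ in the layer.

A leaf in this layer that is close enough to $S_t$ still satisfies \eqref{eqn_fill}, and the leaves outside it remain mean-convex. Cut along it, attach the ball of Lemma \ref{lemma_fill}, and smooth by Lemma \ref{lemma_glue}.

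We obtain a smooth AF manifold $X'\supset\Omega$ without boundary, with $R\geq0$ and the same mass as $X$. In $X'$, each $S_{t_0}$ bounds a shrinkable domain. Any horizon in $X'$ lies in $D_0$, by the maximum principle. The metric is unchanged near $\partial D_\tau$ for $\tau\leq\tau_0$, so the avoidance principle confines the horizon to $D_{\tau_0}$. Each of its components then lies in a shrinkable domain, which is impossible. Thus $X'$ satisfies (i).
\end{proof}

\section{Inequivalence of the remaining versions of $\cN$}

\begin{proof}[Proof of Theorem \ref{thm_differ}]
(a) The Euclidean exterior of $\Omega$ satisfies (i)--(iv), so those four masses vanish. Suppose $m_o(\Omega)=0$. Then Lemma \ref{lemma_zero} applies with $A=|\Sigma|$, and $y$ is the restriction of a rigid motion. Letting $f$ approximate characteristic functions, we see that every surface enclosing $\Omega$ in $\R^3$ has area at least $|\Sigma|$. This contradicts the hypothesis.

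\smallskip
(b) The region $\Omega$ will be slightly less than half of a ``bag of gold.'' Fix a small $\eta>0$. Let $X=(\R^3,ds^2+\rho(s)^2g_{S^2})$ have $R\geq0$, agree with the unit 3-sphere for $s\leq\pi-\eta$, and shortly afterward continue as a Schwarzschild manifold through its throat to infinity. It is obtained by cutting off $R$ from $6$ to $0$ in the ordinary differential equation for $\rho$. Its mass is about $\frac12\sin^3\eta$, which we may assume is less than $\epsilon$. All horizons of $X$ lie in the compact region $Z$ bounded by the throat.

Let $\Pi$ be a totally geodesic plane through the center of symmetry. On the round part of $\Pi$, which is larger than a hemisphere, the Jacobi operator is $-\Delta-2$. So on a large disk in $\Pi$, reaching well beyond the throat, the Jacobi operator has a negative first Dirichlet eigenvalue. Let $f>0$ be the eigenfunction.

Push the boundary of one of the half-spaces inward by the distance $\delta f$. For small $\delta>0$, it becomes strictly mean-convex over a slightly smaller disk. Intersect the resulting domain with a centered ball that contains $Z$ in its interior and meets $\Pi$ within that smaller disk. Round off the convex edge, away from $Z$. This gives an extendable allowable region $\Omega_\delta$, diffeomorphic to a ball. Let $M_\delta$ be its exterior.

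We claim that for small $\delta$, neither $\Omega_\delta$ nor $M_\delta$ contains a horizon. Otherwise, take such horizons for a sequence $\delta\to0$, and divide the associated varifolds by their masses. A subsequence converges to a nonzero stationary varifold, with compact support in a closed half-space bounded by $\Pi$.

By the strong maximum principle \cite{SW}, if the support lies on one side of a totally geodesic plane and touches it, then it contains the whole plane. This is impossible, as the support is compact. So the support lies in the open half-space, and it continues to do so as we rotate the half-space about an axis of symmetry in $\Pi$. After a half turn this is absurd, which proves the claim.

Fix such a small $\delta$, and set $\Omega=\Omega_\delta$. Then $M_\delta$ shows that $m_s(\Omega)\leq m_h(\Omega)<\epsilon$. On the other hand, $\Omega$ contains a round ball $\Omega'\subset S^3$ of radius $\frac\pi2-2\eta$, centered at $s=\frac\pi2$ on the axis normal to $\Pi$. By Corollary \ref{cor_limits}(b), $m_s(\Omega')>\frac12-\epsilon$ if $\eta$ is small. Finally, $m_B$ is monotone by its definition, so $m_B(\Omega)\geq m_B(\Omega')\geq m_h(\Omega')$.
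\end{proof}

\section*{Appendix: smoothing a corner through mean-convex surfaces}

The following variant of the usual corner smoothing (compare \cite{Mi,BMN}) keeps track of the mean curvature of the slices.

\begin{lemma}\label{lemma_glue}
Let $dt^2+\gamma^\pm_t$ be metrics with scalar curvatures $R_\pm>0$, defined for small $\pm t\geq0$ over a closed surface. Suppose that $\gamma_0^-=\gamma_0^+$, and that $H_->H_+>0$ at $t=0$. For all small $\delta>0$, there is a smooth metric $dt^2+\gamma_t$ with $R>0$ that agrees with the given ones for $|t|\geq\delta$, and whose slices are strictly mean-convex for $|t|\leq\delta$.
\end{lemma}

\begin{proof}
Extend both families smoothly past $t=0$, and write $\gamma^-_t-\gamma^+_t=tB_t$. Then $\tr B_0=2(H_--H_+)>0$. Let $\zeta_1$ be smooth, equal to $\min\{t,0\}$ for $|t|\geq1$, and satisfy $\zeta_1''<0$ on $(-1,1)$. Put
$$\zeta(t)=\delta\zeta_1(t/\delta),\qquad\gamma_t=\gamma_t^++\zeta(t)B_t.$$
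For $|t|\leq\delta$, the slices have mean curvature $(1-\zeta')H_++\zeta'H_-+O(\delta)>0$.

The scalar curvature has the form $2K-\tr_\gamma\gamma''+q(\gamma')$, where $q$ is a quadratic form depending on $\gamma$. Hence
$$R=(1-\zeta')R_++\zeta'R_--\zeta'(1-\zeta')\,q(B_0)-\zeta''\tr_\gamma B+O(\delta).$$
The term $-\zeta''\tr_\gamma B$ is nonnegative. Where $\zeta'(1-\zeta')$ is below a small fixed constant, the first two terms therefore make $R$ positive. Elsewhere $-\zeta''\geq c/\delta$ for some $c>0$, and that term dominates.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} Z. An and L.-H. Huang, \emph{Strict stability of the ADM mass and static vacuum extensions}, arXiv:2609.28101.

\bibitem{AJ} M. Anderson and J. Jauregui, \emph{Embeddings, immersions and the Bartnik quasi-local mass conjectures}, Ann. Henri Poincar\'e \textbf{20} (2019).

\bibitem{AKMS} L. Andersson, M. Khuri, M. Mars, and W. Simon, \emph{Spacetime Bartnik mass positivity and temporal monotonicity for black holes}, arXiv:2606.07781.

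\bibitem{Ba} R. Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989).

\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem{Br} H. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001).

\bibitem{BKKS} H. Bray, D. Kazaras, M. Khuri, and D. Stern, \emph{Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds}, J. Geom. Anal. \textbf{32} (2022).

\bibitem{BMN} S. Brendle, F. Marques, and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. \textbf{185} (2011).

\bibitem{CCMM} A. Cabrera Pacheco, C. Cederbaum, S. McCormick, and P. Miao, \emph{Asymptotically flat extensions of CMC Bartnik data}, Classical Quantum Gravity \textbf{34} (2017).

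\bibitem{CH} A. Chau and L. K. Han, \emph{Bartnik mass of CMC surfaces under a spectral non-negativity condition}, arXiv:2606.21816.

\bibitem{CM} T. Colding and W. Minicozzi, \emph{Estimates for parametric elliptic integrands}, Int. Math. Res. Not. (2002).

\bibitem{DM} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. \textbf{216} (2015).

\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025).

\bibitem{EK} M. Eichmair and T. Koerber, \emph{The Penrose inequality in extrinsic geometry}, preprint (2024).

\bibitem{FST} X.-Q. Fan, Y. Shi, and L.-F. Tam, \emph{Large-sphere and small-sphere limits of the Brown--York mass}, Comm. Anal. Geom. \textbf{17} (2009).

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

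\bibitem{J} J. Jauregui, \emph{Smoothing the Bartnik boundary conditions and other results on Bartnik's quasi-local mass}, J. Geom. Phys. \textbf{136} (2019), arXiv:1806.08348.

\bibitem{Li} C. Li, \emph{A polyhedron comparison theorem for 3-manifolds with positive scalar curvature}, Invent. Math. \textbf{219} (2020).

\bibitem{MM} C. Mantoulidis and P. Miao, \emph{Total mean curvature, scalar curvature, and a variational analog of Brown--York mass}, Comm. Math. Phys. \textbf{352} (2017).

\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity \textbf{32} (2015).

\bibitem{Mc1} S. McCormick, \emph{Gluing Bartnik extensions, continuity of the Bartnik mass, and the equivalence of definitions}, Pacific J. Math. \textbf{304} (2020).

\bibitem{Mc2} S. McCormick, \emph{An overview of Bartnik's quasi-local mass}, arXiv:2401.05128.

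\bibitem{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002).

\bibitem{RS} A. Ros and R. Souam, \emph{On stability of capillary surfaces in a ball}, Pacific J. Math. \textbf{178} (1997).

\bibitem{SST} K. Shiohama, T. Shioya, and M. Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge University Press, 2003.

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989).

\bibitem{Ta} J. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations \textbf{2} (1977).

\bibitem{Wh} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000).

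\end{thebibliography}

\end{document}
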